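\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\def\C{{\mathbf C}}
\def\R{{\mathbf R}}
\def\Q{{\mathbf Q}}
\def\Z{{\mathbf Z}}
\def\cB{{\mathcal B}}
\def\cT{{\mathcal T}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SL}{SL}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Symmetric Liouville inequalities]{Symmetric Liouville inequalities in fixed number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Liouville's inequality bounds a product of differences of conjugates of algebraic numbers from below by powers of their Mahler measures, with exponents given by the degrees. Evertse asked how far these exponents can be lowered when the numbers generate fixed number fields. We show that the degrees can be replaced by the number of conjugates which occur in the product. For two linearly disjoint fields this holds up to an absolute factor, and a product along any matching has exponents $2+\sqrt2+\epsilon$. For a field with doubly transitive Galois group, the product of the mutual distances of $k$ conjugates has exponent less than $k+\sqrt k$, while in general it cannot be less than $k-1$. The proof combines the Subspace Theorem with a trace estimate for Casimir operators.
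\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Two algebraic numbers of small height cannot be very close to each other. Let $\alpha$ and $\beta$ be non conjugate algebraic numbers of degrees $r$ and $s$, with conjugates $\alpha^{(i)}$, $\beta^{(j)}$ and Mahler measures $M(\alpha)$, $M(\beta)$. The resultant of their minimal polynomials is a non zero integer. Hence, for every set $E$ of pairs $(i,j)$, we have the \emph{Liouville inequality}
\begin{equation}\label{L1}
\prod_{(i,j)\in E}|\alpha^{(i)}-\beta^{(j)}|\geq 2^{-rs}M(\alpha)^{-s}M(\beta)^{-r}.
\end{equation}
In the same way the discriminant gives, for every $\Sigma\subset\{1,\dots,r\}$,
\begin{equation}\label{L2}
\prod_{\{i,j\}\subset\Sigma}|\alpha^{(i)}-\alpha^{(j)}|\geq 2^{-r(r-1)/2}M(\alpha)^{-(r-1)}.
\end{equation}
In both cases we pay for all the conjugates, however few of them appear on the left.

Roth's theorem lowers one exponent of \eqref{L1} when the other number is kept fixed. Evertse \cite{Esurvey,Esym,Edist} raised the problem of lowering both exponents of \eqref{L1}, and the exponent of \eqref{L2}, when $\alpha$ and $\beta$ run over the generators of given number fields. The exponents he obtained are still of the order of the degrees. In this paper we find the true order of magnitude under natural independence hypotheses on the fields.

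In this introduction we only use the archimedean absolute value; the proofs allow any finite set of places. All the constants $c$ below are positive, independent of $\alpha$ and $\beta$, and not effective.

We begin with two fields $K_1$ and $K_2$, of degrees $r,s\geq2$. As in \cite{Esurvey,Esym}, we suppose that they are \emph{linearly disjoint}: $[K_1K_2:\Q]=rs$.

\begin{theorem}\label{introA} (cf. Theorem \ref{twofields}) Suppose that every $i$ occurs in at most $p$ pairs of $E$, and every $j$ in at most $q$ pairs. Let $\lambda,\mu>2$ satisfy $(\lambda-2)(\mu-2)>2$. Then, for all generators $\alpha$ of $K_1$ and $\beta$ of $K_2$,
$$\prod_{(i,j)\in E}|\alpha^{(i)}-\beta^{(j)}|\geq c\,M(\alpha)^{-\lambda p}M(\beta)^{-\mu q}.$$
\end{theorem}

The exponents depend neither on the degrees nor on the number of factors. One may take $\lambda=\mu=2+\sqrt2+\epsilon$. This is optimal up to an absolute factor: for totally real fields and $E=A\times B$, the inequality with $p=|B|$ and $q=|A|$ is false when $\lambda+\mu<2$. One may also take $\lambda=2+\epsilon$, and obtain a Roth theorem over $K_1$ with an explicit power of the height of the target (Corollary \ref{moving}).

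We now pass to \eqref{L2}. Let $K$ be a number field of degree $r$. Following \cite{Edist}, denote by $\kappa(\Sigma)$ the infimum of the $\kappa$ such that the left side of \eqref{L2} is at least $c\,M(\alpha)^{-\kappa}$ for every generator $\alpha$ of $K$. We call $K$ \emph{doubly transitive} if the Galois group acts transitively on the ordered pairs of distinct embeddings of $K$. This is the analogue of linear disjointness for a single field. It holds when the Galois group is $S_r$, or $A_r$ with $r\geq4$.

\begin{theorem}\label{introB} (cf. Theorem \ref{onefield} and Corollary \ref{sharp}) Let $K$ be doubly transitive and let $|\Sigma|=k\geq2$. Then
\begin{equation}\label{kappa}
\kappa(\Sigma)\leq\frac{r-1}{r}\left(k+\sqrt{\frac{k(r-k)}{r-1}}\right)<k+\sqrt k .
\end{equation}
If $\Sigma$ is stable under complex conjugation, then $\kappa(\Sigma)\geq k-1$.
\end{theorem}

For such $\Sigma$ we thus have $\kappa(\Sigma)=k+O(\sqrt k)$, uniformly in $r$. For $k=r$ and $k=r-1$ the bound \eqref{kappa} equals $r-1$. By \cite{Edist} this is the exact value when $k=r$, and when $k=r-1$ and the missing embedding is real.

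For two doubly transitive fields, Theorem \ref{introA} can be made asymptotically sharp as well.

\begin{theorem}\label{introC} (cf. Theorem \ref{both}) Let $K_1$ and $K_2$ be linearly disjoint and doubly transitive. Let $E=A\times B$, with $|A|=k\geq1$ and $|B|=l\geq1$. Then, for all generators $\alpha$ and $\beta$,
$$\prod_{(i,j)\in E}|\alpha^{(i)}-\beta^{(j)}|\geq c\,M(\alpha)^{-l(1+k^{-1/2})-8}\,M(\beta)^{-k(1+l^{-1/2})-8}.$$
\end{theorem}

If $A$ and $B$ are stable under complex conjugation, this product is infinitely often $O(M(\alpha)^{-l}M(\beta)^{-k})$. Theorem \ref{both} also treats an arbitrary set $E$. When the two fields are totally real, it determines the admissible exponents up to a factor $2$ and an additive constant.

We do not find the exact value of $\kappa(\Sigma)$, and our method does not give \eqref{kappa} for every Galois group (cf. Remark \ref{cyclic}).

\smallskip

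The three theorems come from a single inequality, Theorem \ref{main}, on the clusters formed by the conjugates. We evaluate at the conjugates all the $\SL_2$--invariant polynomials of some large degree, and apply the Subspace Theorem to the resulting integral point. A polynomial is small when it vanishes to high order along the diagonals defined by the clusters. The difficulty lies in the exceptional subspaces: they correspond to unknown algebraic relations between the conjugates, and we need many small linear forms on each of them. We deal with all of them at once. The order of vanishing along a diagonal is controlled by a Casimir operator. Its mean value on a subspace is estimated by a trace, and for a rational subspace we may average the trace over the Galois group. What is left is an elementary question on vectors of sum zero in a euclidean space.

\smallskip

Let us review the earlier work. In \cite{Esym}, for $r,s\geq3$, Evertse describes the sets of places for which both exponents of \eqref{L1} can be multiplied by some factor smaller than one. This includes sets containing most of the pairs, on which Theorem \ref{introA} says nothing new. For \eqref{L2} he proved $\kappa(\Sigma)\leq\frac{41}{42}(r-1)$ when $k=2$, in \cite{Ered}, and
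$$\kappa(\Sigma)\leq r-1-\frac{(r-k)^2}{135r}\qquad(2\leq k\leq r-2)$$
in \cite{Edist}, for every field of degree $r\geq4$. Mignotte and Payafar \cite{MP} had obtained $\kappa(\Sigma)\leq2$ for $k=2$ and $K$ normal. It is essential to fix the field: by Bugeaud and Mignotte \cite{BM}, the exponent in \eqref{L2} can otherwise be as large as $(1-1/k)r$. The optimality of \eqref{L1} when only the degrees are fixed is studied in \cite{dist}.

The use of the Subspace Theorem on filtered linear systems of high degree goes back to Faltings and W\"ustholz \cite{FW}. It was developed by Evertse and Ferretti \cite{EF}, Corvaja and Zannier \cite{CZ}, and Ru and Vojta \cite{RV}. The estimate of the slope of a filtration by the trace of a hermitian operator is a known device in the study of semistability, cf. Totaro \cite{To} and Klyachko \cite{Kl}. Our contribution is its application to the Casimir operators of the diagonals, together with the Galois average.

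\section{Notations and basic facts}

\subsection{Tools from diophantine approximation}

Let $L\subset\C$ be a finite Galois extension of $\Q$, with group $G$. Let $S$ be a finite set of places of $\Q$ containing $\infty$. For every $v\in S$ we fix an extension to $L$ of the usual absolute value $|\cdot|_v$. For $v=\infty$ it is the one induced by $\C$.

Suppose that $z\in L$ has minimal polynomial $a\prod_i(X-z_i)$ over $\Z$, with $a>0$. Its Mahler measure is $M(z)=a\prod_i\max(1,|z_i|)$. By Gauss' lemma,
\begin{equation}\label{gauss}
|a|_w\prod_i\max(1,|z_i|_w)=1\quad\text{for every finite place $w$ of $L$.}
\end{equation}

For $z,z'\in L$ we put
$$\delta_v(z,z'):=\frac{|z-z'|_v}{\max(1,|z|_v)\max(1,|z'|_v)}\leq\min(2,|z-z'|_v).$$
We will use the following standard facts.

\begin{itemize}
\item The function $\delta_v$ lies between the chordal distance and twice this distance. Therefore
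\begin{equation}\label{chain}
\delta_v(z_0,z_k)\leq2k\max_{1\leq i\leq k}\delta_v(z_{i-1},z_i).
\end{equation}

\item By the product formula, for $z\neq z'$,
\begin{equation}\label{liouville}
-\log\delta_v(z,z')\leq[L:\Q]\log\bigl(2M(z)M(z')\bigr).
\end{equation}

\item The Subspace Theorem of Schmidt and Schlickewei, cf. \cite{Sch} and \cite[Chapter 7]{BG}. We state it so as to include the trivial case $d=1$.
\end{itemize}

\begin{theorem}\label{subspace} Let $d\geq1$ and $\epsilon>0$. For every $v\in S$, let $\ell_{v,1},\dots,\ell_{v,d}$ be linearly independent linear forms in $d$ variables with coefficients in $L$. There are a constant $c>0$ and finitely many proper subspaces of $\Q^d$ such that every non zero $y\in\Z^d$ outside these subspaces satisfies
$$\prod_{v\in S}\prod_{k=1}^d|\ell_{v,k}(y)|_v\geq c\Vert y\Vert^{-\epsilon}.$$
\end{theorem}

\subsection{Tools from the representations of $\SL_2$}\label{sl2}

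We refer to \cite[Lecture 11]{FH} for the structure of the representations of $\mathfrak{sl}_2$.

Let $\Lambda$ be a finite set and let $m_i$, for $i\in\Lambda$, be positive integers. Let $V$ be the space of complex polynomials in the variables $X_i$ having degree at most $m_i$ in $X_i$. The operators
$$e_i=\partial_i,\qquad f_i=m_iX_i-X_i^2\partial_i,\qquad h_i=m_i-2X_i\partial_i$$
define commuting actions of $\mathfrak{sl}_2$ on $V$, one for each $i$.

We give $V$ the hermitian product for which the monomials are orthogonal and $\Vert\prod_i X_i^{k_i}\Vert^2=\prod_i\binom{m_i}{k_i}^{-1}$. Then $f_i$ is the adjoint of $e_i$. Consequently
$$A_i^1=e_i+f_i,\qquad A_i^2=\sqrt{-1}\,(e_i-f_i),\qquad A_i^3=h_i$$
are self adjoint.

For $I\subset\Lambda$, a subscript $I$ on $m$, $e$, $f$, $h$ or $A^b$ denotes the sum over $i\in I$. The \emph{Casimir operator} of $I$ is
$$C_I:=h_I^2+2e_If_I+2f_Ie_I=\sum_{b=1}^3(A_I^b)^2 .$$
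Its eigenvalues have the form $w(w+2)$, where $w$ is an integer, $0\leq w\leq m_I$ and $w\equiv m_I \pmod 2$. The corresponding eigenspace $V_I(w)$ is spanned by the polynomials $f_I^kP$ with $k\geq0$, $e_IP=0$ and $h_IP=wP$.

Let $\Omega_I$ be the operator which acts on $V_I(w)$ as multiplication by $(m_I-w)/2$, and put $W:=V_\Lambda(0)$. A family of subsets of $\Lambda$ will be called \emph{nested} if any two of its members are disjoint or comparable. We record the following properties.

\begin{itemize}
\item $\Omega_I$ is a polynomial in $C_I$ with rational coefficients. It is defined over $\Q$, self adjoint and non negative. Moreover
\begin{equation}\label{casimir}
(m_I-2\Omega_I)^2\leq C_I .
\end{equation}

\item $C_I$ commutes with $e_I,f_I,h_I$ and with $e_j,f_j,h_j$ for $j\notin I$. Thus $\Omega_I$ and $\Omega_J$ commute when $I$ and $J$ are disjoint or comparable. In particular every $\Omega_I$ preserves $W$. If $\cT$ is a nested family, $W$ has a basis of polynomials with rational coefficients which are eigenvectors of all the $\Omega_I$, $I\in\cT$.

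\item $W$ is the space of invariants of $\SL_2$. Its elements are the $P\in V$ such that, whenever $ad-bc=1$,
\begin{equation}\label{invariance}
P\bigl((X_i)_i\bigr)=\prod_i(cX_i+d)^{m_i}\cdot P\Bigl(\Bigl(\frac{aX_i+b}{cX_i+d}\Bigr)_i\Bigr).
\end{equation}
It contains every product of differences $X_i-X_j$ which has degree exactly $m_i$ in each $X_i$.
\end{itemize}

\section{Clusters of conjugates}

From now on $G$ acts on the finite set $\Lambda$, and every orbit has at least two elements.

\begin{definition} A {\rm configuration} is a family $x=(x_i)_{i\in\Lambda}$ of distinct elements of $L$ such that $\sigma(x_i)=x_{\sigma i}$ for all $\sigma\in G$ and $i\in\Lambda$.
\end{definition}

If $O$ is an orbit, the $x_i$ with $i\in O$ are the conjugates of one algebraic number. We denote by $M_O(x)$ its Mahler measure and by $a_O(x)$ the leading coefficient of its minimal polynomial. For example, if $\Lambda$ is the set of embeddings of a field $K$ in $L$, the configurations correspond to the generators of $K$.

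\begin{definition}\label{clusters} Let $x$ be a configuration, $v\in S$ and $C\geq1$. A {\rm system of clusters} for $x$ at $v$, with constant $C$, is a function $t\geq0$ on the subsets of $\Lambda$ having at least two elements, whose support is nested, and such that
$$\delta_v(x_i,x_j)\leq C\exp\Bigl(-\sum_{I\supset\{i,j\}}t(I)\Bigr)\qquad\text{for all } i\neq j.$$
\end{definition}

One system of clusters accounts for all the mutual distances.

\begin{lemma}\label{exist} For every configuration $x$ and every $v\in S$ there is a system of clusters $t_v$, with constant $2|\Lambda|$, such that
$$-\log\delta_v(x_i,x_j)\leq\sum_{I\supset\{i,j\}}t_v(I)\qquad\text{for all } i\neq j.$$
\end{lemma}

\begin{proof} For $u>0$, let $\Gamma_u$ be the graph on $\Lambda$ which joins $i$ and $j$ when $\delta_v(x_i,x_j)\leq e^{-u}$. For $|I|\geq2$, let $t_v(I)$ be the Lebesgue measure of the set of $u$ for which $I$ is a connected component of $\Gamma_u$. It is finite because the $x_i$ are distinct. The graphs decrease as $u$ grows, so the support of $t_v$ is nested.

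Fix $i\neq j$ and put $u_0=\sum_{I\supset\{i,j\}}t_v(I)$. The points $i$ and $j$ are connected in $\Gamma_u$ exactly when $0<u\leq u_0$. This gives $-\log\delta_v(x_i,x_j)\leq u_0$. It also gives $\delta_v(x_i,x_j)\leq2|\Lambda|e^{-u_0}$, by \eqref{chain} if $u_0>0$ and trivially if $u_0=0$.
\end{proof}

We now attach a constant to every subset of $\Lambda$. Fix positive rational weights $n_i$ which are constant on the orbits. Write $n(O)$ for their common value on the orbit $O$, and put
$$n_I:=\sum_{i\in I}n_i,\qquad H_n(x):=\sum_On(O)\log M_O(x).$$

\begin{definition}\label{balanced} A family $(u_i)_{i\in\Lambda}$ of vectors of the euclidean space $\R^\Lambda$ is {\rm balanced} if $\sum_iu_i=0$ and $\langle u_{\sigma i},u_{\sigma j}\rangle=\langle u_i,u_j\rangle$ for all $\sigma$, $i$, $j$. For $I\subset\Lambda$ we put
$$\gamma(I):=\frac12\min\Bigl(n_I-\Bigl\Vert\sum_{i\in I}u_i\Bigr\Vert\Bigr),$$
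the minimum being taken over the balanced families with $\Vert u_i\Vert=n_i$ for every $i$.
\end{definition}

These families form a compact set. It is not empty: take for each orbit the vertices of a regular simplex centered at the origin, in mutually orthogonal subspaces. By the triangle inequality,
\begin{equation}\label{monotone}
0\leq\gamma(I)\leq\gamma(J)\qquad\text{if } I\subset J.
\end{equation}

\section{Invariant polynomials near the diagonals}

We keep the notations of \S\ref{sl2}. In this section we show that a common eigenvector of the $\Omega_I$ gains from all the clusters at the same time.

\begin{lemma}\label{order} Let $\mathfrak a_I$ be the ideal generated by the $X_i-X_j$ with $i,j\in I$. If $P\in V$ and $\Omega_IP=\omega P$, then $P\in\mathfrak a_I^{\omega}$.
\end{lemma}

\begin{proof} Put $w=m_I-2\omega$. Suppose first that $e_IP=0$ and $h_IP=wP$. The first equation says that $P$ depends on the $X_i$, $i\in I$, only through their differences. The second says that $P$ is homogeneous of degree $\omega$ in these variables. Hence $P\in\mathfrak a_I^\omega$.

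The derivation $\sum_{i\in I}X_i^2\partial_i$ sends $X_i-X_j$ to $X_i^2-X_j^2$ for $i,j\in I$, so it preserves $\mathfrak a_I$ and its powers. Thus $f_I$ preserves $\mathfrak a_I^\omega$, and all of $V_I(w)$ is contained in this ideal.
\end{proof}

\begin{proposition}\label{size} Let $\cT$ be a nested family, and let $P\in W$ have rational coefficients and satisfy $\Omega_IP=\omega_IP$ for $I\in\cT$. Let $v\in S$ and $C\geq1$. There is a constant $c$ with the following property. For every configuration $x$ and every system of clusters $t$ for $x$ at $v$, with constant $C$ and support in $\cT$,
$$|P(x)|_v\leq c\prod_{i}\max(1,|x_i|_v)^{m_i}\cdot\exp\Bigl(-\sum_{I\in\cT}t(I)\omega_I\Bigr).$$
\end{proposition}

\begin{proof} The implied constants in this proof do not depend on $x$ or $t$.

Choose a tree with vertex set $\Lambda$ in which every $I\in\cT$ spans a subtree. To build it, go through the members of $\cT\cup\{\Lambda\}$ by increasing size, and join the components already present inside each of them. For an edge $\varepsilon=\{i,j\}$, arbitrarily oriented, put $Y_\varepsilon=X_i-X_j$. The $Y_\varepsilon$, together with one variable $X_{i_0}$, form a system of linear coordinates. The ideal $\mathfrak a_I$, for $I\in\cT$, is generated by the $Y_\varepsilon$ with $\varepsilon\subset I$. By Lemma \ref{order}, every monomial $X_{i_0}^k\prod_\varepsilon Y_\varepsilon^{k_\varepsilon}$ of $P$ satisfies
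\begin{equation}\label{monomials}
\sum_{\varepsilon\subset I}k_\varepsilon\geq\omega_I\qquad\text{for all } I\in\cT .
\end{equation}

Fix disjoint $v$--adic balls around the integers $0,1,\dots,|\Lambda|$. One of them, with center $b$, contains no $x_i$. Then $|b-x_i|_v\asymp\max(1,|x_i|_v)$ for every $i$. The points $x_i'=1/(b-x_i)$ are therefore bounded, and
$$|x_i'-x_j'|_v\ll\delta_v(x_i,x_j)\ll\exp\Bigl(-\sum_{I\supset\{i,j\}}t(I)\Bigr).$$
By \eqref{monomials}, each monomial of $P$ has at $x'$ an absolute value
$$\ll\exp\Bigl(-\sum_It(I)\sum_{\varepsilon\subset I}k_\varepsilon\Bigr)\leq\exp\Bigl(-\sum_It(I)\omega_I\Bigr).$$
Finally $P(x)=\prod_i(b-x_i)^{m_i}P(x')$ by \eqref{invariance}.
\end{proof}

\section{The inequality for clusters}

We can now state the inequality from which all our lower bounds follow.

\begin{theorem}\label{main} Let $\epsilon>0$ and $C\geq1$. There is a constant $c$ such that, for every configuration $x$ and all systems of clusters $t_v$ for $x$ at $v\in S$ with constant $C$,
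$$\sum_{v\in S}\sum_It_v(I)\gamma(I)\leq(1+\epsilon)H_n(x)+c .$$
\end{theorem}

The proof rests on a lemma of linear algebra, for which we need some notation. Suppose that the degrees $m_i$ are constant on the orbits. Let $W_L$ be the space of elements of $W$ with coefficients in $L$. The group $G$ acts semilinearly on $W_L$: the element $\sigma$ acts on the coefficients and sends $X_i$ to $X_{\sigma i}$. For every configuration $x$ we have
\begin{equation}\label{equivariance}
(\sigma P)(x)=\sigma\bigl(P(x)\bigr).
\end{equation}

For every nested family $\cT$ we fix a basis $\cB(\cT)$ of $W$ made of common eigenvectors of the $\Omega_I$, $I\in\cT$, with rational coefficients. We denote the eigenvalues of $P\in\cB(\cT)$ by $\omega_I(P)$.

\begin{lemma}\label{trace} Let $U\subset W_L$ be a $G$--stable $L$--subspace of codimension $d\geq1$. There is a balanced family $(u_i)$, with $\Vert u_i\Vert^2=m_i(m_i+2)$, which has the following property. For every nested family $\cT$ and every function $t\geq0$ on $\cT$, there is a subset $\cB'\subset\cB(\cT)$ which maps to a basis of $W_L/U$ and satisfies
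$$\sum_{P\in\cB'}\sum_{I\in\cT}t(I)\omega_I(P)\geq\frac d2\sum_{I\in\cT}t(I)\Bigl(m_I-\Bigl\Vert\sum_{i\in I}u_i\Bigr\Vert\Bigr).$$
\end{lemma}

We first deduce the theorem, and prove the lemma afterwards.

\begin{proof}[Proof of Theorem \ref{main}] Write $H=H_n(x)$. By Definition \ref{clusters} and \eqref{liouville}, there is $c_1>0$, independent of $x$ and of the $t_v$, such that
\begin{equation}\label{total}
\sum_{v\in S}\sum_It_v(I)\leq c_1(H+1).
\end{equation}
Put $\eta=\epsilon/(2c_1)$.

\smallskip

\emph{Choice of the degrees.} We take $m_i=Nn_i$, where the positive integer $N$ satisfies two conditions. The first is that $Nn(O)$ is an integer divisible by $2(|O|-1)$ for every orbit $O$. The second is that every balanced family with $\Vert u_i\Vert^2=m_i(m_i+2)$ satisfies
\begin{equation}\label{largeN}
\frac12\Bigl(m_I-\Bigl\Vert\sum_{i\in I}u_i\Bigr\Vert\Bigr)\geq N(\gamma(I)-\eta)\qquad\text{for all } I\subset\Lambda .
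\end{equation}
The second condition holds for all large $N$. Indeed the families $(u_i/N)$ are bounded, and their limit points as $N\to\infty$ are balanced families with norms $n_i$.

\smallskip

\emph{The integral point.} By Galois descent, $W_L$ has a basis $P_1,\dots,P_\nu$ of elements fixed by $G$. We may suppose that their coefficients are algebraic integers. For a configuration $x$ put
$$a(x):=\prod_Oa_O(x)^{Nn(O)},\qquad y(x):=\bigl(a(x)P_1(x),\dots,a(x)P_\nu(x)\bigr).$$
The coordinates of $y(x)$ are rational by \eqref{equivariance}, and integral by \eqref{gauss}. Moreover $\Vert y(x)\Vert\ll e^{NH}$. The polynomial
$$\prod_O\ \prod_{i,j\in O,\ i\neq j}(X_i-X_j)^{Nn(O)/(2(|O|-1))},$$
where the inner product is over ordered pairs, belongs to $W$ and does not vanish at $x$. Hence $y(x)\neq0$.

To $P=\sum_kb_kP_k\in W_L$ we attach the linear form $\ell_P(y)=\sum_kb_ky_k$. Thus $\ell_P(y(x))=a(x)P(x)$.

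\smallskip

\emph{Choice of the linear forms.} Suppose that the theorem is false. Then there is a sequence of configurations, with systems of clusters, along which
$$\sum_v\sum_It_v(I)\gamma(I)-(1+\epsilon)H\longrightarrow+\infty .$$
By \eqref{total}, $H$ tends to infinity. Passing to a subsequence, we may suppose that the support $\cT_v$ of $t_v$ is the same for all the terms.

Let $T\subset\Q^\nu$ be a subspace of smallest dimension containing $y(x)$ for infinitely many terms, and keep only these terms. Then $d:=\dim T\geq1$, and every proper subspace of $T$ contains $y(x)$ for only finitely many terms. Let $U$ be the space of the $P\in W_L$ such that $\ell_P$ vanishes on $T$. It has codimension $d$. It is $G$--stable, because $T$ is rational and the $P_k$ are fixed by $G$.

For each term of the sequence and each $v\in S$, Lemma \ref{trace} applied to $\cT_v$ and $t_v$ gives a subset $\cB'_v\subset\cB(\cT_v)$. There are finitely many possibilities, so we may suppose that $\cB_v'$ is the same for all the terms. The $d$ forms $\ell_P$, $P\in\cB'_v$, are linearly independent on $T$.

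\smallskip

\emph{The contradiction.} By \eqref{gauss},
$$\prod_{v\in S}\Bigl(|a(x)|_v\prod_i\max(1,|x_i|_v)^{m_i}\Bigr)=e^{NH}.$$
Proposition \ref{size}, Lemma \ref{trace}, \eqref{largeN} and \eqref{total} now give
\begin{align*}
\sum_{v\in S}\sum_{P\in\cB'_v}\log|\ell_P(y(x))|_v
&\leq dNH-dN\sum_{v\in S}\sum_It_v(I)(\gamma(I)-\eta)+O(1)\\
&\leq dN\bigl(H-(1+\epsilon)H+\eta c_1H\bigr)+O(1)\\
&=-\tfrac12\epsilon dNH+O(1).
\end{align*}
On the other hand, apply Theorem \ref{subspace} to the lattice $T\cap\Z^\nu$, with $\epsilon/4$ in place of $\epsilon$. All but finitely many terms lie outside the exceptional subspaces. For these terms the same sum is at least $-\frac14\epsilon NH-O(1)$. This is impossible, since $H$ tends to infinity.
\end{proof}

\begin{proof}[Proof of Lemma \ref{trace}] Let $\Pi$ be the orthogonal projection of $V$ onto the orthogonal complement of $U\otimes_L\C$ in $W$. It has rank $d$. For an operator $B$ on $V$ put $\tau(B):=\Tr(\Pi B\Pi)/d$. If $B\geq0$ then $\tau(B)\geq0$, and $\tau(1)=1$. Hence $\tau(B)^2\leq\tau(B^2)$ for every self adjoint $B$.

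\smallskip

\emph{The balanced family.} Define
$$g_{ij}:=\frac1{|G|}\sum_{\sigma\in G}\sum_{b=1}^3\tau\bigl(A^b_{\sigma i}A^b_{\sigma j}\bigr).$$
For fixed $b$, the operators $A^b_i$ are self adjoint and commute. So $(g_{ij})$ is a real symmetric matrix, and it is clearly $G$--invariant. For real numbers $\xi_i$ we have
\begin{equation}\label{gram}
\sum_{i,j}\xi_i\xi_jg_{ij}=\frac1{|G|}\sum_{\sigma}\sum_b\tau\Bigl(\Bigl(\sum_i\xi_iA^b_{\sigma i}\Bigr)^2\Bigr)\geq0 .
\end{equation}
Thus $g_{ij}=\langle u_i,u_j\rangle$ for some vectors $u_i\in\R^\Lambda$. Taking for $\xi$ the characteristic function of $I$ in \eqref{gram}, we find
\begin{equation}\label{normsum}
\Bigl\Vert\sum_{i\in I}u_i\Bigr\Vert^2=\frac1{|G|}\sum_\sigma\tau(C_{\sigma I}).
\end{equation}
For $I=\{i\}$ this gives $\Vert u_i\Vert^2=m_i(m_i+2)$. For $I=\Lambda$ it gives $\sum_iu_i=0$, because $C_\Lambda$ vanishes on $W$. So the family is balanced. By \eqref{casimir}, \eqref{normsum} and the Cauchy--Schwarz inequality,
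\begin{equation}\label{meanorder}
\frac1{|G|}\sum_\sigma\tau(m_I-2\Omega_{\sigma I})\leq\Bigl\Vert\sum_{i\in I}u_i\Bigr\Vert .
\end{equation}

\smallskip

\emph{The basis.} Fix $\cT$ and $t$. For $\sigma\in G$ consider the self adjoint non negative operator
$$\Theta_\sigma:=\sum_{I\in\cT}t(I)\Omega_{\sigma I},$$
which preserves $W$. The polynomials $\sigma P$, for $P\in\cB(\cT)$, form a basis of $W$ made of eigenvectors of $\Theta_\sigma$. The eigenvalue of $\sigma P$ is $\theta(P):=\sum_It(I)\omega_I(P)$. For $z>0$, let $F_\sigma^z\subset W_L$ be the span of the $\sigma P$ with $\theta(P)\geq z$.

The semilinear bijection $\sigma$ maps $F_1^z$ onto $F_\sigma^z$ and preserves $U$. Hence the dimension of the image of $F_\sigma^z$ in $W_L/U$ does not depend on $\sigma$. Denote it by $d(z)$.

Order $\cB(\cT)$ by decreasing values of $\theta$. Let $\cB'$ consist of the elements whose image in $W_L/U$ is not in the span of the images of the previous ones. It maps to a basis, and exactly $d(z)$ of its elements satisfy $\theta(P)\geq z$. Therefore
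$$\sum_{P\in\cB'}\theta(P)=\int_0^\infty d(z)\,dz .$$

\smallskip

\emph{The trace estimate.} Let $\Pi_\sigma^z$ be the orthogonal projection onto $F_\sigma^z\otimes_L\C$. The operator $\Pi\,\Pi_\sigma^z\,\Pi$ has rank $d(z)$ and eigenvalues in $[0,1]$. So its trace is at most $d(z)$. Since $\int_0^\infty\Pi_\sigma^z\,dz$ coincides with $\Theta_\sigma$ on $W$, we get
$$\sum_{P\in\cB'}\theta(P)\geq\Tr(\Pi\,\Theta_\sigma\Pi)=d\sum_{I\in\cT}t(I)\,\tau(\Omega_{\sigma I})$$
for every $\sigma\in G$. We average over $\sigma$ and apply \eqref{meanorder}.
\end{proof}

\section{Lower bounds for products of differences}

In this section $L$ contains all the conjugates of the fields under consideration. The implied constants are independent of $\alpha$ and $\beta$. The statements of the introduction are the case $S=\{\infty\}$, since $\delta_\infty(z,z')\leq|z-z'|$.

\subsection{Two linearly disjoint fields}

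Let $K_1$ and $K_2$ be linearly disjoint, of degrees $r,s\geq2$. Let $O_1$ and $O_2$ be their sets of embeddings, and let $\Lambda$ be the disjoint union of these. Linear disjointness means that $G$ is transitive on $O_1\times O_2$.

The conjugates of two generators $\alpha$ and $\beta$ form a configuration. Indeed, if $\alpha^{(i)}=\beta^{(j)}$ held for one pair, it would hold for all of them, which is impossible since $r\geq2$.

Put
$$\phi(X,Y):=\tfrac12\bigl(X+Y-\sqrt{X^2+Y^2}\bigr)\qquad(X,Y\geq0).$$
This function is homogeneous of degree one and non decreasing in each variable.

\begin{lemma}\label{gammatwo} If $|I\cap O_1|=a$ and $|I\cap O_2|=b$, then
$$\gamma(I)\geq\phi\bigl(a\,n(O_1),\,b\,n(O_2)\bigr).$$
\end{lemma}

\begin{proof} Let $(u_i)$ be a balanced family with $\Vert u_i\Vert=n_i$. By transitivity, $\langle u_i,u_j\rangle$ has the same value for all $(i,j)\in O_1\times O_2$. The sum of these $rs$ values is $-\Vert\sum_{i\in O_1}u_i\Vert^2$, so the common value is at most zero. Hence
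$$\Bigl\Vert\sum_{i\in I}u_i\Bigr\Vert^2\leq\Bigl\Vert\sum_{i\in I\cap O_1}u_i\Bigr\Vert^2+\Bigl\Vert\sum_{i\in I\cap O_2}u_i\Bigr\Vert^2\leq a^2n(O_1)^2+b^2n(O_2)^2 .$$
This is the required bound.
\end{proof}

\begin{theorem}\label{twofields} Let $p,q\geq1$ be integers. For $v\in S$, let $E_v\subset O_1\times O_2$ be a set in which every $i\in O_1$ occurs at most $p$ times and every $j\in O_2$ at most $q$ times. Let $\lambda,\mu>2$ satisfy $(\lambda-2)(\mu-2)>2$. Then, for all generators $\alpha$ of $K_1$ and $\beta$ of $K_2$,
$$\prod_{v\in S}\prod_{(i,j)\in E_v}\delta_v(\alpha^{(i)},\beta^{(j)})\gg M(\alpha)^{-\lambda p}M(\beta)^{-\mu q}.$$
\end{theorem}

\begin{proof} Decreasing $\lambda$ and $\mu$ slightly, we may suppose that they are rational. The hypothesis gives $(\lambda+\mu-2)^2>\lambda^2+\mu^2$, that is, $\phi(\lambda,\mu)>1$. Choose the weights $n(O_1)=\lambda p$ and $n(O_2)=\mu q$.

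Let $E_v(I)$ be the number of pairs of $E_v$ contained in $I$. With $a$ and $b$ as in Lemma \ref{gammatwo}, we have $E_v(I)\leq\min(ap,bq)$. Hence $\gamma(I)\geq\phi(\lambda,\mu)E_v(I)$. For the systems $t_v$ of Lemma \ref{exist} we obtain
\begin{equation}\label{count}
-\sum_{v}\sum_{(i,j)\in E_v}\log\delta_v(\alpha^{(i)},\beta^{(j)})\leq\sum_v\sum_It_v(I)E_v(I).
\end{equation}
By Theorem \ref{main} with $1+\epsilon=\phi(\lambda,\mu)$, the right side is at most $\lambda p\log M(\alpha)+\mu q\log M(\beta)+O(1)$.
\end{proof}

The case $p=1$ is a Roth theorem with moving targets. In contrast with \cite{Vo}, the height of the target need not be small compared with that of $\alpha$.

\begin{corollary}\label{moving} For $v\in S$, let $j_v:O_1\to O_2$ be a map whose fibres have at most $q$ elements. For every $\epsilon>0$ and all generators $\alpha$ and $\beta$,
$$\prod_{v\in S}\prod_{i\in O_1}\delta_v(\alpha^{(i)},\beta^{(j_v(i))})\gg M(\alpha)^{-2-\epsilon}M(\beta)^{-q(3+2/\epsilon)}.$$
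\end{corollary}

\subsection{One doubly transitive field}

Let now $\Lambda$ be the set of embeddings of a doubly transitive field $K$ of degree $r\geq2$, and take all the weights equal to $1$.

In a balanced family of unit vectors, the products $\langle u_i,u_j\rangle$ with $i\neq j$ are all equal. Since the vectors have sum zero, their value is $-1/(r-1)$. Consequently, if $|I|=j$,
\begin{equation}\label{gammaone}
\Bigl\Vert\sum_{i\in I}u_i\Bigr\Vert=\rho_j:=\sqrt{\frac{j(r-j)}{r-1}}\qquad\text{and}\qquad\gamma(I)=\frac{j-\rho_j}2 .
\end{equation}

\begin{theorem}\label{onefield} Let $2\leq k\leq r$ and $\kappa=\frac{r-1}r(k+\rho_k)$. For $v\in S$, let $\Sigma_v\subset\Lambda$ have at most $k$ elements. For every $\epsilon>0$ and every generator $\alpha$ of $K$,
$$\prod_{v\in S}\prod_{\{i,j\}\subset\Sigma_v}\delta_v(\alpha^{(i)},\alpha^{(j)})\gg M(\alpha)^{-\kappa-\epsilon}.$$
\end{theorem}

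\begin{proof} We have $j^2-\rho_j^2=\frac r{r-1}\,j(j-1)$. By \eqref{gammaone} and the triangle inequality, $|\rho_{j+1}-\rho_j|\leq1$. So $j+\rho_j$ is non decreasing in $j$. Let $I\subset\Lambda$ and $j=|I\cap\Sigma_v|\leq k$. Using \eqref{monotone} we find
$$\binom j2=\frac{r-1}r\,(j+\rho_j)\,\gamma(I\cap\Sigma_v)\leq\kappa\,\gamma(I).$$
The left side is the number of pairs of $\Sigma_v$ contained in $I$. For the systems $t_v$ of Lemma \ref{exist}, it follows that
$$-\sum_v\sum_{\{i,j\}\subset\Sigma_v}\log\delta_v(\alpha^{(i)},\alpha^{(j)})\leq\kappa\sum_v\sum_It_v(I)\gamma(I).$$
We conclude by Theorem \ref{main}.
\end{proof}

\begin{remark}\label{cyclic} Theorem \ref{main} holds for every Galois group, but $\gamma(I)$ may be small. For a cyclic field of degree $r$, the vertices of a regular polygon form a balanced family. Two consecutive embeddings then have $\gamma(I)\leq1-\cos(\pi/r)$. This is why we ask for double transitivity.
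\end{remark}

\subsection{Two doubly transitive fields}

\begin{theorem}\label{both} Let $K_1$ and $K_2$ be linearly disjoint and doubly transitive, of degrees at least two. For $v\in S$, let $E_v\subset O_1\times O_2$. The inequality
$$\prod_{v\in S}\prod_{(i,j)\in E_v}\delta_v(\alpha^{(i)},\beta^{(j)})\gg M(\alpha)^{-\kappa_1-8}M(\beta)^{-\kappa_2-8}$$
holds for all generators $\alpha$ and $\beta$ in each of the following cases.

a) $E_v=A_v\times B_v$ with $|A_v|\leq k$ and $|B_v|\leq l$, where $k,l\geq1$, and
$$\kappa_1=l(1+k^{-1/2}),\qquad\kappa_2=k(1+l^{-1/2}).$$

b) $\kappa_1=2\lambda$ and $\kappa_2=2\mu$, where $\lambda,\mu\geq0$ satisfy
\begin{equation}\label{density}
2\,|E_v\cap(A\times B)|\leq\lambda|A|+\mu|B|
\end{equation}
for all $v\in S$, $A\subset O_1$ and $B\subset O_2$.
\end{theorem}

\begin{proof} Let $t_v$ be the systems given by Lemma \ref{exist} on $\Lambda=O_1\sqcup O_2$. Put $\psi(a)=(a-\sqrt a)/2$. This function vanishes at $0$ and $1$ and is non decreasing on the non negative integers.

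For $A\subset O_1$ with $|A|\geq2$, put $t'_v(A)=\sum_{I\cap O_1=A}t_v(I)$. This is a system of clusters, with the same constant, for the conjugates of $\alpha$. By \eqref{gammaone}, the constant $\gamma(A)$ attached to $K_1$ is at least $\psi(|A|)$. Theorem \ref{main} thus gives
\begin{equation}\label{first}
\sum_v\sum_It_v(I)\psi(|I\cap O_1|)\leq(1+\epsilon)\log M(\alpha)+O(1).
\end{equation}
The same holds for $O_2$ and $\beta$.

Call $I$ \emph{mixed} if it meets both $O_1$ and $O_2$. With all the weights equal to $1$, Lemma \ref{gammatwo} gives $\gamma(I)\geq\phi(1,1)=1/(2+\sqrt2)$ for mixed $I$. By Theorem \ref{main} again,
\begin{equation}\label{mixed}
\sum_v\sum_{I\text{ mixed}}t_v(I)\leq(2+\sqrt2)(1+\epsilon)\log\bigl(M(\alpha)M(\beta)\bigr)+O(1).
\end{equation}

If $I$ is not mixed, then $E_v(I)=0$. We claim that, for mixed $I$,
\begin{equation}\label{claim}
E_v(I)\leq(\kappa_1+4)\psi(|I\cap O_1|)+(\kappa_2+4)\psi(|I\cap O_2|)+1 .
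\end{equation}
Since $6+\sqrt2<8$, the theorem follows from \eqref{count}, \eqref{first}, \eqref{mixed} and \eqref{claim}, with $\epsilon$ small.

To prove the claim we use that, for $a\geq1$,
$$a-1\leq4\psi(a)\qquad\text{and}\qquad(a-1)^2\leq a(a-1)=2(a+\sqrt a)\psi(a).$$

In case (a), let $a=|I\cap A_v|\leq k$ and $b=|I\cap B_v|\leq l$. We may suppose that $a,b\geq1$. Then
\begin{align*}
E_v(I)=ab&=(a-1)(b-1)+(a-1)+(b-1)+1\\
&\leq\frac l{2k}(a-1)^2+\frac k{2l}(b-1)^2+(a-1)+(b-1)+1\\
&\leq(\kappa_1+4)\psi(a)+(\kappa_2+4)\psi(b)+1 .
\end{align*}

In case (b), let $a=|I\cap O_1|$ and $b=|I\cap O_2|$. Remove from $I$ one element of $O_1$ and one of $O_2$. We lose at most $a+b-1$ pairs. By \eqref{density},
$$E_v(I)\leq\Bigl(\frac\lambda2+1\Bigr)(a-1)+\Bigl(\frac\mu2+1\Bigr)(b-1)+1 ,$$
and this implies \eqref{claim}.
\end{proof}

\section{Generators with many close conjugates}

It remains to show that the exponents cannot be much improved. The construction below needs no hypothesis on the Galois group.

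\begin{proposition}\label{examples} Let $K$ be a number field of degree $r$. Let $\Sigma$ be a set of $k\geq1$ embeddings of $K$ which is stable under complex conjugation. Let $D$ be a positive integer which is not a square in $K$. For every $Q\geq1$ there is a generator $\alpha$ of $K$ such that
$$M(\alpha)\asymp Q^{k/2},\qquad|\alpha^{(i)}-\sqrt D|\ll Q^{-1}\ \ (i\in\Sigma),\qquad|\alpha^{(i)}|\ll1\ \ (i\notin\Sigma).$$
The implied constants do not depend on $Q$.
\end{proposition}

\begin{proof} Let $K'=K(\sqrt D)$, and denote by $z\mapsto z'$ its non trivial automorphism over $K$. Every embedding $i$ of $K$ has two extensions $i^{\pm}$ to $K'$, according to the sign of the image of $\sqrt D$. We write $z_i$ for the image of $z$ under $i^+$. Fix a generator $\zeta$ of $K$ and put
$$\theta(b):=\frac{\zeta+b+\sqrt D}{\zeta+b-\sqrt D}\qquad(b=1,\dots,r^2).$$
These numbers satisfy $\theta(b)'=\theta(b)^{-1}$.

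Let $c_0$ be a large constant. Put $\xi_i=c_0+\log Q$ for $i\in\Sigma$ and $\xi_i=c_0$ otherwise. The vector with coordinate $\pm\xi_i/2$ at $i^\pm$ has sum zero and is invariant under complex conjugation. By Dirichlet's unit theorem it is at bounded distance from the logarithmic embedding of a unit $\varepsilon$ of $K'$, the bound depending only on $K'$. The unit $\eta=\varepsilon/\varepsilon'$ satisfies $\eta'=\eta^{-1}$ and $\log|\eta_i|=\xi_i+O(1)$. We fix $c_0$, independently of $Q$, so that $|\theta(b)_i\eta_i|\geq2$ for all $b$ and $i$.

For $i\neq j$, the quotient $\theta(b)_i/\theta(b)_j$ is a rational function of $b$ of degree at most two. It tends to $1$ at infinity and is not identically $1$, so it takes the value $\eta_j/\eta_i$ at most twice. Since $r(r-1)<r^2$, we can choose $b$ so that $z:=\theta(b)\eta$ has pairwise distinct images $z_i$. Put
$$\alpha:=\sqrt D\,\frac{z+1}{z-1}.$$
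From $z'=z^{-1}$ we get $\alpha\in K$. Its conjugates are
$$\alpha^{(i)}=\sqrt D+\frac{2\sqrt D}{z_i-1}.$$
They are distinct, so $\alpha$ generates $K$, and they satisfy the stated bounds.

Finally, the absolute logarithmic heights of $\alpha$ and $\eta$ differ by $O(1)$. The height of $\eta$ is $\frac k{2r}\log Q+O(1)$. Hence $\log M(\alpha)=\frac k2\log Q+O(1)$.
\end{proof}

\begin{corollary}\label{sharp} a) If $\Sigma$ is stable under complex conjugation and $|\Sigma|=k\geq2$, then $\kappa(\Sigma)\geq k-1$.

b) Let $K_1$ and $K_2$ be linearly disjoint. Let $A\subset O_1$ and $B\subset O_2$ be non empty and stable under complex conjugation. There are generators $\alpha$ and $\beta$, of arbitrarily large Mahler measures, such that
$$\prod_{(i,j)\in A\times B}|\alpha^{(i)}-\beta^{(j)}|\ll M(\alpha)^{-|B|}M(\beta)^{-|A|}.$$

c) Let $E\subset O_1\times O_2$, and suppose that
$$\prod_{(i,j)\in E}|\alpha^{(i)}-\beta^{(j)}|\gg M(\alpha)^{-\lambda}M(\beta)^{-\mu}$$
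for all generators. Then $2|E\cap(A\times B)|\leq\lambda|A|+\mu|B|$ for all $A$ and $B$ as in (b).
\end{corollary}

\begin{proof} For the numbers of Proposition \ref{examples}, the product over the pairs of $\Sigma$ is $\ll Q^{-k(k-1)/2}\ll M(\alpha)^{-(k-1)}$. This proves (a).

For (b) and (c), apply the proposition to $(K_1,A)$ and to $(K_2,B)$, with the same $D$ and $Q$. The product over $E$ is $\ll Q^{-|E\cap(A\times B)|}$, while $M(\alpha)\asymp Q^{|A|/2}$ and $M(\beta)\asymp Q^{|B|/2}$. Let $Q$ tend to infinity.
\end{proof}

Thus, for totally real fields as in Theorem \ref{both}, condition \eqref{density} is necessary for the exponents $(\lambda,\mu)$ and sufficient for the exponents $(2\lambda+8,2\mu+8)$.

We end with a heuristic remark. A field has about $X^2$ generators of Mahler measure at most $X$. If $k$ given real conjugates behaved like independent random numbers, they would lie within $\delta$ of each other with probability about $\delta^{k-1}$. The tightest cluster would then have diameter about $X^{-2/(k-1)}$. This suggests that neither the square root in Theorem \ref{introB} nor the hypothesis on the Galois group is needed.

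\begin{conjecture} For every number field $K$ and every set $\Sigma$ of at least two embeddings of $K$, we have $\kappa(\Sigma)\leq|\Sigma|$.
\end{conjecture}

\end{document}
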